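\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\Orb}{\mathbb O}
\newcommand{\vac}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title{Irregular singularities and the irreducibility of associated varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using coinvariants on the Riemann sphere with irregular singularities at both $0$ and $\infty$, we prove that the associated variety of a self-contragredient vertex operator algebra has at most one irreducible component with symplectic singularities.

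We deduce the irreducibility conjecture of Arakawa and Moreau for all simple affine vertex algebras and all simple affine $\W$-algebras of non-critical level. In particular, whenever the associated variety of $L_k(\g)$ lies in the nilpotent cone, it is the closure of a single orbit.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a complex simple Lie algebra $\g$ and a level $k\in\C$, and write $L_k(\g)$ for the corresponding simple affine vertex algebra. Like every finitely strongly generated vertex algebra $V$, it has an \emph{associated variety} $X_V$, which is a conic Poisson variety \cite{Zhu,Ar1}. One calls $V$ \emph{quasi-lisse} if $X_V$ has finitely many symplectic leaves \cite{AK}. For $L_k(\g)$ this means that the variety lies in the nilpotent cone $\mathcal N\subset\g\cong\g^*$.

Arakawa and Moreau conjectured that the associated variety of a simple, positively graded, quasi-lisse vertex operator algebra is irreducible \cite{AM1,AM2}. The basic case is the assertion
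\begin{equation}\label{conj}
X_{L_k(\g)}\subset\mathcal N\quad\Longrightarrow\quad X_{L_k(\g)}=\overline{\Orb}\ \text{ for a nilpotent orbit }\Orb .
\end{equation}
This is an affine analogue of the irreducibility theorem for primitive ideals \cite{Jos,Gin}. To our knowledge it has been established only at levels where the variety could be computed. These include the critical level, the admissible levels \cite{Ar2}, and certain non-admissible levels \cite{AM1,AM2,AM3,ADFLM}. A conjectural description of further cases is given in \cite{SYZ}. The associated varieties of finite orbifolds have recently been treated in \cite{Rie}.

The first result of this paper, Theorem \ref{mthm}, is that if $V$ is self-contragredient then at most one irreducible component of $X_V$ has symplectic singularities. It requires no knowledge of the null vectors or the modules of $V$. From it we deduce, in Theorem \ref{Wthm}, that \eqref{conj} holds for every $\g$ at every non-critical level, and that the conjecture holds for the simple $\W$-algebras $\W_k(\g,f)$ for every nilpotent $f$.

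We view a point of $X_V$ as a character at infinity, as in the construction of Gaudin models by Vicedo and Young \cite{VY}, which builds on \cite{FFR,FFT}. There, one forms coinvariants on the sphere with modules attached to both fixed points $0,\infty$ of a group of rotations. A character $\chi$ at infinity produces the mildest irregular singularity. A state inserted at a further point then acts on the coinvariants, and to leading order it acts as a polynomial in the Lax matrix.

Here we put an irregular singularity at \emph{each} fixed point. The two characters are points $\chi_1,\chi_2$ of $X_V$, and the states we insert are the relations of $V$. The resulting equations say, to leading order, that the Lax matrix
\[ \mathcal L(u)=\chi_1+uz+u^2\chi_2\qquad(\text{written here for }V=L_k(\g)) \]
takes values in $X_V$. They are set up in \S\ref{sec: co}. The invariant form of $V$ supplies a non-zero formal solution $Z=\sum_jZ_js^j$. In \S\ref{sec: pf} we use symplectic geometry to show that $Z$ has exponential type. We then show that a non-zero solution of exponential type can exist only if there really is such a curve $\mathcal L$ in $X_V$. A curve lies in one component, so irreducibility follows.

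We end with some comments on the ingredients and on what remains open.

The series $Z$ is a pairing of Whittaker vectors, of the kind studied for Verma modules in \cite{Bra,Gai}. The filtration of \S\ref{sec: lax} is modelled on the degeneration of conformal blocks to a nodal curve \cite{TUY}. Lemma \ref{lem: lines} is a version for singular weighted cones of familiar facts about lines on contact manifolds; see \cite{Keb}.

We do not prove the conjecture for an arbitrary simple quasi-lisse $V$. Theorem \ref{mthm} assumes that $V$ is self-contragredient, and we do not know whether the components of $X_V$ always have symplectic singularities. The latter hypothesis is used only in Lemma \ref{lem: lines}. Nor do we address the companion conjecture that $X_V$ is equidimensional when $V$ is simple but not quasi-lisse.

\section{Coinvariants with two irregular singularities}\label{sec: co}
\subsection{Vertex algebras and associated varieties}\label{sec: va}
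The ground field is $\C$. Throughout, $V$ is a purely even conformal vertex algebra such that
\[ V=\bigoplus_{\Delta\in\frac12\Z_{\geq0}}V_\Delta,\qquad V_0=\C\vac, \]
and $V$ is strongly generated by a finite set $A$ of homogeneous vectors of positive weight. We write $\Delta_v$ for the weight of $v$ and set $v_n:=v_{(n+\Delta_v-1)}$ for $n\in\Delta_v+\Z$. Thus $v_n$ lowers weights by $n$.

The restricted dual $V'$ is a $V$-module \cite{FHL}, with
\begin{equation}\label{contra}
\la v_nf,b\ra=e^{\pi\ii\Delta_v}\sum_{j\geq0}\frac1{j!}\la f,(L_1^jv)_{-n}b\ra .
\end{equation}
We assume throughout that $V$ is \emph{self-contragredient}, and fix an isomorphism of modules $\theta:V\to V'$ with $\la\theta\vac,\vac\ra=1$. The assumption amounts to saying that $V$ is simple and $L_1V_1=0$; cf.\ \cite{Li}.

Let $C_2(V)$ be the span of the vectors $b_{(-2)}c$. The quotient $R_V:=V/C_2(V)$ is a graded Poisson algebra, with product $b_{(-1)}c$ and bracket $b_{(0)}c$ \cite{Zhu}. The bracket has weight $-1$. The polynomial ring $\C[A]$, graded by weight, surjects onto $R_V$. We call a homogeneous element of the kernel a \emph{relation}. The associated variety $X=X_V\subset\C^A$ is the zero set of the relations. It is stable under the action
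\[ t\cdot\chi:=(t^{2\Delta_a}\chi_a)_{a\in A},\qquad t\in\C^\times . \]
Its irreducible components are $\C^\times$-stable Poisson subvarieties. We assume that $X$ is not a point, since in that case there is nothing to prove.

\subsection{The marked points $0$ and $\infty$}
Pick irreducible components $X_1,X_2$ of $X$, possibly equal. For $v\in V$ let $v^{(i)}$ be its image in $\C[X_i]$, and let $\xi_v^{(i)}:=\{v^{(i)},\cdot\}$ be the Hamiltonian vector field on $X_i$.

To the point $\infty$ we attach the map $\phi:V\to\C[X_1]$, $b\mapsto b^{(1)}$. To the point $0$ we attach the formal series
\[ \psi:=\sum_{d\in\frac12\Z_{\geq0}}s^{2d}\psi_d,\qquad \psi_d\in V_d\otimes\C[X_2]_d, \]
defined by $\la\theta\psi_d,b\ra=e^{-\pi\ii d}\,b^{(2)}$ for $b\in V_d$. Note that $\psi_0=\vac$.

\begin{lem}\label{lem: wh}
For $v\in V_\Delta$ and $b\in V$ we have
\begin{align*}
\phi(v_nb)&=0\quad(n<-\Delta), & v_n\psi&=0\quad(n>\Delta),\\
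\phi(v_{-\Delta}b)&=v^{(1)}\phi(b), & v_\Delta\psi&=s^{2\Delta}v^{(2)}\psi,\\
\phi(v_{1-\Delta}b)&=\xi^{(1)}_v\phi(b), & v_{\Delta-1}\psi&=-s^{2\Delta-2}\big(\xi^{(2)}_v+(L_1v)^{(2)}\big)\psi .
\end{align*}
\end{lem}
\begin{proof}
The left column restates the definition of $R_V$. For $b\in V_{d-n}$, \eqref{contra} gives
\[ \la\theta v_n\psi_d,b\ra=e^{\pi\ii(\Delta-n)}\,e^{-\pi\ii(d-n)}\sum_{j\geq0}\frac1{j!}\big((L_1^jv)_{(\Delta-n-j-1)}b\big)^{(2)} . \]
Only the terms with $j\leq\Delta-n$ survive, and the right column follows.
\end{proof}

\begin{rem}
For an affine vertex algebra, the value of $\phi$ at $\chi\in\g^*$ is, up to sign conventions, the coinvariant defined by the module $\C_\chi$ at infinity in \cite{VY}, with trivial cyclic group.
\end{rem}

\subsection{Words}
A \emph{word} is a formal product $w=v^1_{n_1}\cdots v^q_{n_q}$ of modes of homogeneous vectors. We call the factors \emph{letters} and the $n_i$ their \emph{indices}. Define
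\[ |w|:=\sum_i(\Delta_{v^i}+n_i)\in\Z,\qquad m(w):=\max_{1\leq i\leq q+1}(n_i+\dots+n_q)\geq0, \]
and
\[ \la w\ra:=\phi(w\psi)\in\C[X_1\times X_2][[s]] . \]
Since $V$ has no negative weights, $w\psi_d=0$ for $d<m(w)$. So $\la w\ra$ is divisible by $s^{2m(w)}$. The empty word gives the series $Z:=\phi(\psi)=1+O(s)$.

\subsection{The Lax matrix and symbols}\label{sec: lax}
Let $U\subset X_1\times X_2$ be a non-empty smooth affine open subset, and put $\OO:=\C[U]$. Consider the graded polynomial ring
\[ P:=\OO\big[s,\ x_{a,n}: a\in A,\ n\in\Delta_a+\Z,\ |n|<\Delta_a\big],\qquad \deg s=1,\quad\deg x_{a,n}=\Delta_a-|n|, \]
with $P_0=\OO$. We also set $x_{a,-\Delta_a}:=a^{(1)}$ and $x_{a,\Delta_a}:=a^{(2)}$. Write $n^+:=\max(n,0)$. The \emph{Lax matrix} is the tuple $\mathcal L(u)=(\mathcal L_a(u))_{a\in A}$, where
\[ \mathcal L_a(u):=\sum_{|n|\leq\Delta_a}s^{2n^+}x_{a,n}\,u^{\Delta_a+n}. \]
For $p\in\C[A]$ of weight $\Delta$, let $p_n\in P_{\Delta+n}$ be the coefficient of $u^{\Delta+n}$ in $p(\mathcal L(u))$. It is divisible by $s^{2n^+}$. Let $I\subset P$ be the homogeneous ideal generated by all the elements $s^{-2n^+}p_n$ with $p$ a relation.

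Given a word $w$ as above, choose for each $i$ a \emph{representative} $p^i\in\C[A]$, of weight $\Delta_{v^i}$, of the class of $v^i$ in $R_V$. The corresponding \emph{symbol} of $w$ is
\[ \sigma(w):=p^1_{n_1}\cdots p^q_{n_q}\in P_{|w|}. \]
It is divisible by $s^{2m(w)}$, because $m(w)\leq\sum_in_i^+$. By default a generator $a\in A$ is represented by itself.

Fix an order on $A$. To a monomial $\mu$ in the variables $x_{a,n}$, $|n|<\Delta_a$, we associate the word $\hat\mu$ in the corresponding modes $a_n$. Its letters are arranged by increasing index, with ties broken by the order on $A$. Then $m(\hat\mu)$ is the sum of the positive indices, and $\deg\mu=|\hat\mu|-2m(\hat\mu)$. Define an $\OO[s]$-linear map
\[ [\,\cdot\,]:P\longrightarrow\OO[[s]],\qquad[\mu]:=s^{-2m(\hat\mu)}\la\hat\mu\ra, \]
and put $\M_r:=[P_{\leq r}]$. Thus $\M_r=0$ for $r<0$, and $[1]=Z$.

\begin{prop}\label{prop: sym}
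Let $w$ be a word, let $m\in\frac12\Z$ satisfy $m\leq m(w)$, and put $r:=|w|-2m$. Then, for any choice of representatives,
\[ s^{-2m}\la w\ra\equiv[s^{-2m}\sigma(w)]\mod\M_{r-1}. \]
In particular $s^{-2m}\la w\ra\in\M_r$.
\end{prop}
\begin{proof} See Appendix \ref{app: sym}. \end{proof}

\subsection{Differential equations}
Differential operators on $U$ act on $\OO[[s]]$ coefficientwise. For $a\in A$ define elements of $P_1$ by
\[ \eta^{(1)}_a:=\sigma(a_{1-\Delta_a}),\qquad\eta^{(2)}_a:=-s^{2-2\Delta_a}\sigma(a_{\Delta_a-1}). \]

\begin{prop}\label{prop: de}
Let $b\in P_r$.
\begin{enumerate}[(i)]
\item If $b\in I$ then $[b]\in\M_{r-1}$.
\item For $a\in A$ and $i=1,2$ we have $\xi^{(i)}_a[b]\equiv[\eta^{(i)}_ab]$ modulo $\M_r$. In particular $\xi_a^{(i)}\M_r\subset\M_{r+1}$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) By $\OO[s]$-linearity we may take $b=\mu s^{-2n^+}p_n$, where $\mu$ is a monomial and $p$ is a relation of weight $\Delta$. Then $p$ represents the vector $v=0\in V_\Delta$. Form a word $w$ by inserting $v_n$ into $\hat\mu$, between the letters of non-positive index and those of positive index. Then $\la w\ra=0$ and $m(w)\geq m(\hat\mu)+n^+$. Apply Proposition \ref{prop: sym} with $m=m(\hat\mu)+n^+$.

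(ii) By the Leibniz rule we may take $b=\mu$. Lemma \ref{lem: wh} gives
\[ \xi^{(1)}_a[\mu]=s^{-2m(\hat\mu)}\la a_{1-\Delta_a}\hat\mu\ra,\qquad
\big(\xi^{(2)}_a+(L_1a)^{(2)}\big)[\mu]=-s^{-2(m(\hat\mu)+\Delta_a-1)}\la\hat\mu\,a_{\Delta_a-1}\ra . \]
We have $m(a_{1-\Delta_a}\hat\mu)\geq m(\hat\mu)$ and $m(\hat\mu\,a_{\Delta_a-1})\geq m(\hat\mu)+\Delta_a-1$. So Proposition \ref{prop: sym} applies to both right-hand sides, and gives the claim.
\end{proof}

\section{Statement of main results}\label{sec: mr}
\subsection{Symplectic components}
Let $Y$ be an irreducible component of $X$. Denote by $Y^\circ$ the set of smooth points of $Y$ at which the Poisson structure is non-degenerate, and by $\Omega$ the symplectic form on $Y^\circ$. We call $Y$ \emph{symplectic} if $Y^\circ\neq\emptyset$ and $\Omega$ extends to a regular $2$-form on one, and hence every, resolution of singularities of $Y$. This is Beauville's condition \cite{Bea}, except that $Y$ need not be normal.

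\subsection{Lines and conics}
Let $\gamma=(\gamma_a(u))_{a\in A}$ be a morphism $\C\to X$. We call $\gamma$ a \emph{line} if $\deg\gamma_a\leq\Delta_a$ for all $a$, and a \emph{conic} if $\deg\gamma_a\leq2\Delta_a$ for all $a$. Constant maps are allowed. A conic \emph{joins} $\chi_1$ to $\chi_2$ if
\[ \gamma(0)=\chi_1\qquad\text{and}\qquad\lim_{u\to\infty}u^{-1}\cdot\gamma(u)=\chi_2 . \]

\subsection{Irreducibility}
\begin{thm}\label{mthm}
Let $V$ be as in \S\ref{sec: va}, and let $X_1,X_2$ be symplectic components of $X_V$. Then the pairs of points joined by a conic are Zariski dense in $X_1\times X_2$, and $X_1=X_2$.

In particular, if every component of $X_V$ is symplectic then $X_V$ is irreducible.
\end{thm}

Let $f\in\g$ be nilpotent and let $\mathcal S_f$ be the Slodowy slice at $f$. Denote by $\W_k(\g,f)$ the simple quotient of the universal affine $\W$-algebra $\W^k(\g,f)$. For $f=0$ we have $\W_k(\g,0)=L_k(\g)$ and $\mathcal S_0=\g$.

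\begin{thm}\label{Wthm}
Let $\g$ be a simple Lie algebra and let $k\neq-h^\vee$.
\begin{enumerate}[(i)]
\item If $X_{L_k(\g)}\subset\mathcal N$, then $X_{L_k(\g)}$ is the closure of a single nilpotent orbit.
\item If $\W_k(\g,f)$ is quasi-lisse, then its associated variety is irreducible. It is the closure of one connected component of $\Orb\cap\mathcal S_f$, for some nilpotent orbit $\Orb$.
\end{enumerate}
\end{thm}

\begin{rem}
At the critical level one has $X_{L_k(\g)}=\mathcal N$; see \cite{Ar2}. So \eqref{conj} holds at every level.
\end{rem}

\section{Proofs}\label{sec: pf}
\subsection{Lines on a symplectic component}
Let $Y$ be a symplectic component. Let $E$ be its Euler vector field, which acts as $\Delta$ on functions of weight $\Delta$, and put $\alpha:=\iota_E\Omega$. The form $\Omega$ has weight $1$, so $d\alpha=\Omega$.

\begin{lem}\label{lem: reg}
Let $T$ be a smooth irreducible variety and $g:T\to Y$ a morphism whose image meets $Y^\circ$. Then the rational forms $g^*\Omega$ and $g^*\alpha$ are regular on $T$.
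\end{lem}
\begin{proof}
Take a resolution of $Y$ which is an isomorphism over $Y^\circ$. By properness, $g$ lifts to it away from a closed subset of codimension at least two. Hence $g^*\Omega$ is regular away from that subset, and therefore everywhere.

Apply this to the map $\C^\times\times T\to Y$, $(t,\tau)\mapsto t\cdot g(\tau)$. It pulls $\Omega$ back to $t^2g^*\Omega+2t\,dt\wedge g^*\alpha$, so $g^*\alpha$ is regular too.
\end{proof}

\begin{lem}\label{lem: lines}
There is a non-empty open subset $Y^\bullet\subset Y^\circ$, meeting no other component of $X$, such that every line $\gamma$ in $X$ with $\gamma(0)\in Y^\bullet$ has the following properties:
\begin{enumerate}[(i)]
\item $\Omega(E,\dot\gamma(0))=0$;
\item if $\dot\gamma(0)=0$ then $\gamma$ is constant.
\end{enumerate}
\end{lem}
\begin{proof}
If $\gamma(0)$ lies on no component other than $Y$, then $\gamma$ maps into $Y$. So it is enough to consider lines in $Y$. Let $\Gamma:T\times\C\to Y$ be a family of lines, with $T$ smooth, affine and irreducible and with $\Gamma(T\times\{0\})\subset Y^\circ$. By Lemma \ref{lem: reg},
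\[ \Gamma^*\alpha=c(u)\,du+\beta(u), \]
where $c(u)$ and $\beta(u)$ are polynomials in $u$ whose coefficients are respectively functions and $1$-forms on $T$.

By the degree bound on lines, $\tilde\Gamma(\tau,t):=t\cdot\Gamma(\tau,t^{-2})$ extends to a morphism $T\times\C\to Y$. Since $\alpha$ has weight $1$ and $\alpha(E)=0$,
\[ \tilde\Gamma^*\alpha=-2t^{-1}c(t^{-2})\,dt+t^2\beta(t^{-2}). \]
This is regular at $t=0$, again by Lemma \ref{lem: reg}. Therefore $c=0$ and $\beta(u)=\beta_0+u\beta_1$. Taking $T$ to be a point proves (i). In general we obtain
\begin{equation}\label{beta}
\iota_{\partial_u}\Gamma^*\Omega=\beta_1,
\end{equation}
which does not depend on $u$.

The non-constant lines in $Y$ with $\dot\gamma(0)=0$ form a variety. To prove (ii) it suffices to show that its map $\gamma\mapsto\gamma(0)$ to $Y$ is not dominant. Suppose it is. Then there is a family $\Gamma$ as above, consisting of such lines, which is dominant. The left side of \eqref{beta} vanishes at $u=0$, and hence everywhere. At a general point of $T\times\C$, the map $\Gamma$ is a submersion into $Y^\circ$. Since $\Omega$ is non-degenerate, $\partial_u\Gamma=0$ there. So the lines of the family are constant, a contradiction.
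\end{proof}

\subsection{The zero set of $I$}
From now on $X_1$ and $X_2$ are symplectic, and $U\subset X_1^\bullet\times X_2^\bullet$. We write $E$ for the Euler vector field of the first factor. The $\xi^{(1)}_a$ span the tangent spaces of $X_1^\circ$ and $U$ is affine. So we may choose $c_a\in\OO$ with
\[ E=\sum_ac_a\xi^{(1)}_a,\qquad\text{and we set}\qquad\epsilon:=\sum_ac_a\eta^{(1)}_a\in P_1 . \]

\begin{lem}\label{lem: zero}
Consider a zero $(\chi_1,\chi_2;s,x_{a,n})$ of $I$, where $(\chi_1,\chi_2)\in U$.
\begin{enumerate}[(i)]
\item If $s\neq0$, then a conic joins $\chi_1$ to $\chi_2$.
\item If $s=0$, then $\epsilon=0$.
\item If $s=0$ and all the $\eta_a^{(i)}$ vanish, then $x_{a,n}=0$ whenever $|n|<\Delta_a$.
\end{enumerate}
\end{lem}
\begin{proof}
If $s\neq0$ then $p(\mathcal L(u))=0$ for every relation $p$. So $u\mapsto\mathcal L(u/s)$ is a conic, and it joins $\chi_1$ to $\chi_2$.

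Suppose $s=0$, and define $\gamma^1,\gamma^2:\C\to\C^A$ by
\[ \gamma^1_a(u):=\sum_{-\Delta_a\leq n\leq0}x_{a,n}u^{\Delta_a+n},\qquad
\gamma^2_a(u):=\sum_{0\leq n\leq\Delta_a}x_{a,n}u^{\Delta_a-n}. \]
Let $p$ be a relation of weight $\Delta$. A term of $s^{-2n^+}p_n$ with indices $n_1,n_2,\dots$ survives at $s=0$ exactly when $\sum n_i^+=(\sum n_i)^+$, that is, when no two indices have opposite signs. So for $n\leq0$ this element becomes the coefficient of $u^{\Delta+n}$ in $p(\gamma^1)$. For $n\geq0$ it becomes the coefficient of $u^{\Delta-n}$ in $p(\gamma^2)$. Hence $\gamma^1$ and $\gamma^2$ are lines in $X$, with $\gamma^i(0)=\chi_i$.

Moreover, at our point,
\[ \eta_a^{(1)}=\dot\gamma^1_a(0),\qquad\eta_a^{(2)}=-\dot\gamma^2_a(0). \]
(When $\Delta_a=\frac12$, the $\eta_a^{(i)}$ are divisible by $s$ and both sides are zero.) In particular $\epsilon=\sum_ac_a\,da^{(1)}(\dot\gamma^1(0))=\pm\Omega(E,\dot\gamma^1(0))$. Parts (ii) and (iii) now follow from Lemma \ref{lem: lines}.
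\end{proof}

\subsection{A finite system of equations}
Let $\D_q$ be the space of algebraic differential operators on $U$ of order at most $q$, with $\D_q=0$ for $q<0$.

\begin{prop}\label{prop: fin}
There are finitely many monomials $\mu_1=1,\mu_2,\dots,\mu_h$ in the variables $x_{a,n}$ such that, with $r_i:=\deg\mu_i$ and $F_i:=[\mu_i]$, the following hold.
\begin{enumerate}[(i)]
\item For every $r$,
\begin{equation}\label{span}
\M_r\subset\sum_{i=1}^h\sum_{l\geq0}s^l\,\D_{r-r_i-l}F_i .
\end{equation}
\item There is $N\geq1$ such that $E^NF_i\in s\M_{r_i+N-1}+\M_{r_i+N-1}$ for all $i$.
\item Suppose no pair in $U$ is joined by a conic. Then there is $N'\geq1$ such that $s^{N'}F_i\in\M_{r_i+N'-1}$ for all $i$, and \eqref{span} holds with the sum restricted to $l<N'$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem: zero}(iii) and the Nullstellensatz, each variable $x_{a,n}$ is nilpotent modulo the homogeneous ideal generated by $I$, $s$ and the $\eta^{(i)}_a$. So this ideal contains $P_r$ for all $r$ greater than some bound. Let the $\mu_i$ be all the monomials of degree at most that bound.

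By induction on $r$, the $\OO$-module $P_r$ is spanned modulo $I$ by the elements
\[ s^l\eta_1\cdots\eta_q\mu_i,\qquad l+q+r_i=r, \]
where each of $\eta_1,\dots,\eta_q$ is some $\eta_a^{(1)}$ or $\eta_a^{(2)}$. Let $\xi_1,\dots,\xi_q$ be the corresponding vector fields. Proposition \ref{prop: de}(ii) gives
\[ [s^l\eta_1\cdots\eta_q\mu_i]\equiv s^l\xi_1\cdots\xi_qF_i\mod\M_{r-1}. \]
Together with Proposition \ref{prop: de}(i), this proves (i) by induction on $r$.

By Lemma \ref{lem: zero}(ii) there are $N\geq1$ and $b\in P_{N-1}$ with $\epsilon^N-sb\in I$. Then
\[ E^NF_i\equiv[\epsilon^N\mu_i]\equiv s[b\mu_i]\mod\M_{r_i+N-1}, \]
which proves (ii).

Under the hypothesis of (iii), Lemma \ref{lem: zero}(i) shows that $s^{N'}\in I$ for some $N'\geq1$. The first claim is then Proposition \ref{prop: de}(i). For the second, omit the spanning elements with $l\geq N'$ from the proof of (i).
\end{proof}

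\subsection{Exponential type}
For $G\in\OO[[s]]$ let $G_j$ denote the coefficient of $s^j$. Let $n_i$ be the sum of the indices of $\hat\mu_i$. Then
\[ F_{i,j}=\phi(\hat\mu_i\psi_d)\in\C[X_1]_{d-n_i}\otimes\C[X_2]_d,\qquad d=\tfrac j2+m(\hat\mu_i). \]
Thus $F_{i,j}$ is homogeneous of total weight $j+O(1)$. Since $m(\hat\mu_i)\geq n_i$, the operator $E$ multiplies $F_{i,j}$ by a real number which is at least $j/2$.

We need the following form of Bernstein's inequality for polynomials.

\begin{lem}\label{lem: bern}
There is a non-empty compact set $K\subset U$, with supremum norm $\|\cdot\|$, having the following property. For each $D\in\D_q$ there is a constant $C$ such that
\[ \|Df\|\leq C(d+1)^q\|f\| \]
for all $d$ and all homogeneous $f\in\C[X_1\times X_2]$ of total weight $d$.
\end{lem}
\begin{proof} See Appendix \ref{app: bern}. \end{proof}

Define
\[ y_j:=j!\sum_{i=1}^h(j+1)^{-r_i}\|F_{i,j}\|\quad(j\geq0),\qquad y_j:=0\quad(j<0). \]
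Since $F_1=Z$, we have $y_0\geq1$. Below, $C$ denotes various constants independent of $j$.

Let $G=s^lDF_i$ with $D\in\D_{r-r_i-l}$. For $j\geq l$, Lemma \ref{lem: bern} gives
\[ \|G_j\|\leq C(j+1)^{r-r_i-l}\|F_{i,j-l}\|\leq C(j+1)^{r-l}\frac{y_{j-l}}{(j-l)!}. \]
Hence, for all $j\geq0$,
\begin{equation}\label{est}
j!\,\|G_j\|\leq C(j+1)^r\,y_{j-l}.
\end{equation}
By \eqref{span}, every $G\in\M_r$ therefore obeys a bound $j!\,\|G_j\|\leq C(j+1)^r\sum_{l=0}^ry_{j-l}$.

\begin{prop}\label{prop: exp}
There is $B\geq1$ such that the sequence $y_jB^{-j}$ is bounded.
\end{prop}
\begin{proof}
By Proposition \ref{prop: fin}(ii), $E^NF_i=sG+G'$ with $G,G'\in\M_{r_i+N-1}$. Put $R:=N+\max_ir_i$. Taking the coefficient of $s^j$, $j\geq1$, we find
\begin{align*}
(j/2)^Nj!\,\|F_{i,j}\|&\leq j\,(j-1)!\,\|G_{j-1}\|+j!\,\|G'_j\|\\
&\leq C(j+1)^{r_i+N}\sum_{l=1}^Ry_{j-l}+C(j+1)^{r_i+N-1}y_j .
\end{align*}
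Divide by $(j+1)^{r_i+N}$ and sum over $i$. This yields
\[ y_j\leq C\sum_{l=1}^Ry_{j-l}+\frac C{j+1}\,y_j . \]
For large $j$ the last term is at most $y_j/2$. So $y_j\leq2C\sum_{l=1}^Ry_{j-l}$ for large $j$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{mthm}}
Suppose the pairs joined by a conic are not dense in $X_1\times X_2$. Then we may choose $U\subset X_1^\bullet\times X_2^\bullet$ containing no such pair.

By Proposition \ref{prop: fin}(iii), $s^{N'}F_i$ is a finite sum of series to which \eqref{est} applies, with $r=r_i+N'-1$ and $l<N'$. Taking the coefficient of $s^{j+N'}$ gives
\[ (j+N')!\,\|F_{i,j}\|\leq C(j+1)^{r_i+N'-1}\sum_{l=1}^{N'}y_{j+l}. \]
Since $(j+N')!\geq(j+1)^{N'}j!$, we obtain
\begin{equation}\label{back}
y_j\leq\frac C{j+1}\sum_{l=1}^{N'}y_{j+l}\qquad\text{for all }j\geq0 .
\end{equation}

By Proposition \ref{prop: exp}, $S:=\sup_{j\geq j_0}y_jB^{-j}$ is finite for every $j_0$. From \eqref{back},
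\[ S\leq\frac{CN'B^{N'}}{j_0+1}\,S . \]
For large $j_0$ this forces $S=0$. Descending induction using \eqref{back} then gives $y_j=0$ for all $j\geq0$. This contradicts $y_0\geq1$, and so the pairs joined by a conic are dense.

In particular some conic $\gamma$ joins a point $\chi_1\in X_1^\bullet$ to a point $\chi_2\in X_2^\bullet$. The only component through $\chi_1$ is $X_1$, so $\gamma$ maps into $X_1$. As $X_1$ is closed and $\C^\times$-stable, it contains $\chi_2$. But the only component through $\chi_2$ is $X_2$. Hence $X_1=X_2$. \qed

\subsection{Proof of Theorem \ref{Wthm}}
Part (i) is the case $f=0$ of part (ii). For (ii) we use the following known facts.
\begin{enumerate}[(a)]
\item For $k\neq-h^\vee$, the algebra $\W^k(\g,f)$ with its Dynkin conformal vector is $\frac12\Z_{\geq0}$-graded and finitely strongly generated, and its weight zero subspace is $\C\vac$ \cite{KW}. Its simple quotient is self-contragredient for this conformal vector \cite{AvE,McR}.
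\item There is an isomorphism of Poisson algebras $R_{\W^k(\g,f)}\cong\C[\mathcal S_f]$, under which the $\C^\times$-action contracts $\mathcal S_f$ to $f$ \cite{DSK,Ar2}.
\item The symplectic leaves of $\mathcal S_f$ are the connected components of its intersections with adjoint orbits. Their symplectic forms are the restrictions of the Kirillov--Kostant forms \cite{GG}.
\item The Kirillov--Kostant form of a nilpotent orbit $\Orb$ extends to a regular $2$-form on any resolution of $\overline\Orb$ \cite{Pan,Bea}.
\end{enumerate}

By (a), $V=\W_k(\g,f)$ satisfies the assumptions of \S\ref{sec: va}. By (b), $X_V$ is a closed conic Poisson subvariety of $\mathcal S_f$. Suppose it has finitely many leaves, and let $Y$ be a component. By (c), $Y$ is the closure of a connected component of $\Orb\cap\mathcal S_f$, for some adjoint orbit $\Orb$. The invariant polynomials of $\g$ are constant on $Y$, and $f\in Y$. Hence $\Orb$ is nilpotent.

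Let $\widetilde Y\to Y$ be a resolution. The image of the composite $\widetilde Y\to\overline\Orb$ meets $\Orb$. By (d) and the first paragraph of the proof of Lemma \ref{lem: reg}, the Kirillov--Kostant form pulls back to a regular form on $\widetilde Y$. By (c), this says that $Y$ is symplectic. Every component of $X_V$ is therefore symplectic, and Theorem \ref{mthm} shows that there is only one. \qed

\appendix
\section{Proof of Proposition \ref{prop: sym}}\label{app: sym}
We use the standard identities
\begin{gather}
[b_j,c_l]=\sum_{i\geq0}\binom{j+\Delta_b-1}{i}(b_{(i)}c)_{j+l},\label{comm}\\
(b_{(-1)}c)_n=\sum_j{:}b_jc_{n-j}{:}\,,\qquad(b_{(-2)}c)_n=-\sum_j(j+\Delta_b)\,{:}b_jc_{n-j}{:}\,,\label{nop}
\end{gather}
where ${:}b_jc_l{:}$ means $b_jc_l$ if $j\leq-\Delta_b$ and $c_lb_j$ otherwise. By Lemma \ref{lem: wh}, \eqref{comm} and induction on the length of a word $w'$, we have $v_nw'\psi=0$ for $n\gg0$. So the sums in \eqref{nop} have finitely many non-zero terms when they are substituted for a letter in $\la w\ra$.

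We argue by induction on the \emph{weight} $\sum_i\Delta_{v^i}$ of $w$. Call a word $w'$ \emph{negligible} if it has smaller weight than $w$, has the same sum of indices, and satisfies $m(w')\geq m$. Then $|w'|\leq|w|-1$, so the inductive hypothesis gives $s^{-2m}\la w'\ra\in\M_{r-1}$. Negligible words may therefore be discarded.

\emph{Reduction to generators.} A letter $\vac_n=\delta_{n,0}$ either kills both sides of the congruence or can be deleted. This deals with words of weight zero. Any vector $v^i$ of positive weight is the sum of two parts. The first is its representative $p^i$, with each monomial $a^1\cdots a^t$ read as $a^1_{(-1)}\cdots a^t_{(-1)}\vac$. The second is a sum of vectors $b_{(-2)}c$. Expand the corresponding letter by \eqref{nop}.

Splitting a letter into several adds new partial sums of indices and removes none. So it does not decrease $m(\cdot)$. The vectors $b_{(-2)}c$ thus contribute negligible words, because $\Delta_b+\Delta_c=\Delta_{v^i}-1$. A monomial contributes, for each tuple $(j_1,\dots,j_t)$ with sum $n_i$, the product of $a^1_{j_1},\dots,a^t_{j_t}$ in some order. We truncate these sums far enough out to retain all the non-zero terms, and also all the tuples in which every $|j_l|\leq\Delta_{a^l}$. The symbols of the resulting words add up to $\sigma(w)$. It therefore suffices to treat words in modes of generators.

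\emph{Ordering.} Call such a word \emph{standard} if its letters $a_n$ occur, from left to right, in five groups:
\[ n<-\Delta_a,\qquad n=-\Delta_a,\qquad|n|<\Delta_a,\qquad n=\Delta_a,\qquad n>\Delta_a, \]
with the middle group ordered as in \S\ref{sec: lax}. In a standard word all negative indices precede all positive ones. So any word in modes of generators can be made standard by exchanges of adjacent letters $b_jc_l\to c_lb_j$ in which $j\geq0$ or $l\leq0$.

In such an exchange, let $t$ be the sum of the indices to the right of the pair. The only partial sum which is lost is $t+l$, and
\[ t+l\leq\max(t,\,t+l+j). \]
Hence $m(\cdot)$ does not decrease, either in the exchanged word or in the words produced by \eqref{comm}. The latter have smaller weight, so they are negligible. The exchange does not alter the symbol.

We may thus assume that $w$ is standard. If it has a letter in the first or last group, then $\sigma(w)=0$ by definition and $\la w\ra=0$ by Lemma \ref{lem: wh}. Otherwise, by the same lemma, a letter in the second group contributes the factor $a^{(1)}$ to $\la w\ra$, and a letter in the fourth group contributes $s^{2\Delta_a}a^{(2)}$. These factors are their symbols. The middle group is a word $\hat\mu$, and $\la\hat\mu\ra=[\sigma(\hat\mu)]$ by definition. So $\la w\ra=[\sigma(w)]$, which completes the proof. \qed

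\section{Proof of Lemma \ref{lem: bern}}\label{app: bern}
Choose a Noether normalisation $\pi:X_1\times X_2\to\C^n$ by homogeneous functions of positive weight, and let $\nu$ be its degree. For some point of $\C^n$ and some $\rho>0$, the preimage of a neighbourhood of the closed polydisc $Q_{2\rho}$ about that point lies in $U$ and consists of $\nu$ disjoint unramified sheets. Put $K:=\pi^{-1}(Q_\rho)$.

Let $f$ be homogeneous of weight $d$. Let $e_i$ be the $i$th elementary symmetric function of the values of $f$ on the fibres of $\pi$. Since $\pi$ is finite and $\C^n$ is normal, $e_i$ is a polynomial. It has weight $id$, and hence ordinary degree at most $2id$. On $Q_\rho$ we have $|e_i|\leq(\nu\|f\|)^i$.

Put $\lambda:=1+1/(d+1)$. The maximum principle, applied on complex lines through the centre, gives
\[ |e_i|\leq\lambda^{2id}(\nu\|f\|)^i\leq(9\nu\|f\|)^i\qquad\text{on }Q_{\lambda\rho}. \]
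The roots of a monic polynomial with coefficients $\pm e_i$ have modulus at most $2\max_i|e_i|^{1/i}$. So $|f|\leq18\nu\|f\|$ on $\pi^{-1}(Q_{\lambda\rho})$.

Every point of $K$ is the centre of a polydisc of radius $\rho/(d+1)$ in one sheet of this set. By Cauchy's estimates, the partial derivatives of $f$ of order at most $q$ are bounded on $K$ by $C(d+1)^q\|f\|$. The coefficients of $D$ are bounded on $K$, and the lemma follows. \qed

\begin{thebibliography}{ADFLM}
\bibitem[Ar1]{Ar1} T. Arakawa, \emph{A remark on the $C_2$-cofiniteness condition on vertex algebras}, Math. Z. \textbf{270} (2012).
\bibitem[Ar2]{Ar2} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of W-algebras}, Int. Math. Res. Not. (2015).
\bibitem[ADFLM]{ADFLM} T. Arakawa, X. Dai, J. Fasquel, B. Li and A. Moreau, \emph{On a series of simple affine VOAs at non-admissible level arising from rank one 4D SCFTs}, preprint (2024).
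\bibitem[AvE]{AvE} T. Arakawa and J. van Ekeren, \emph{Rationality and fusion rules of exceptional W-algebras}, J. Eur. Math. Soc. \textbf{25} (2023).
\bibitem[AK]{AK} T. Arakawa and K. Kawasetsu, \emph{Quasi-lisse vertex algebras and modular linear differential equations}, Progr. Math. \textbf{326} (2018).
\bibitem[AM1]{AM1} T. Arakawa and A. Moreau, \emph{Sheets and associated varieties of affine vertex algebras}, Adv. Math. \textbf{320} (2017).
\bibitem[AM2]{AM2} T. Arakawa and A. Moreau, \emph{On the irreducibility of associated varieties of W-algebras}, J. Algebra \textbf{500} (2018).
\bibitem[AM3]{AM3} T. Arakawa and A. Moreau, \emph{Joseph ideals and lisse minimal W-algebras}, J. Inst. Math. Jussieu \textbf{17} (2018).
\bibitem[Bea]{Bea} A. Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000).
\bibitem[Bra]{Bra} A. Braverman, \emph{Instanton counting via affine Lie algebras I}, CRM Proc. Lecture Notes \textbf{38} (2004).
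\bibitem[DSK]{DSK} A. De Sole and V. Kac, \emph{Finite vs affine W-algebras}, Jpn. J. Math. \textbf{1} (2006).
\bibitem[FFR]{FFR} B. Feigin, E. Frenkel and N. Reshetikhin, \emph{Gaudin model, Bethe ansatz and critical level}, Comm. Math. Phys. \textbf{166} (1994).
\bibitem[FFT]{FFT} B. Feigin, E. Frenkel and V. Toledano Laredo, \emph{Gaudin models with irregular singularities}, Adv. Math. \textbf{223} (2010).
\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, \emph{On axiomatic approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. \textbf{104} (1993).
\bibitem[Gai]{Gai} D. Gaiotto, \emph{Asymptotically free $N=2$ theories and irregular conformal blocks}, arXiv:0908.0307.
\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).
\bibitem[Gin]{Gin} V. Ginzburg, \emph{On primitive ideals}, Selecta Math. \textbf{9} (2003).
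\bibitem[Jos]{Jos} A. Joseph, \emph{On the associated variety of a primitive ideal}, J. Algebra \textbf{93} (1985).
\bibitem[KW]{KW} V. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004).
\bibitem[Keb]{Keb} S. Kebekus, \emph{Lines on contact manifolds}, J. Reine Angew. Math. \textbf{539} (2001).
\bibitem[Li]{Li} H. Li, \emph{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra \textbf{96} (1994).
\bibitem[McR]{McR} R. McRae, \emph{On rationality for $C_2$-cofinite vertex operator algebras}, arXiv:2108.01898.
\bibitem[Pan]{Pan} D. Panyushev, \emph{Rationality of singularities and the Gorenstein property for nilpotent orbits}, Funct. Anal. Appl. \textbf{25} (1991).
\bibitem[Rie]{Rie} A. Riesen, \emph{Associated varieties of finite-group orbifolds}, arXiv:2611.03611.
\bibitem[SYZ]{SYZ} P. Shan, W. Yan and Q. Zhao, \emph{Cyclotomic level maps and associated varieties of simple affine vertex algebras}, preprint (2025).
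\bibitem[TUY]{TUY} A. Tsuchiya, K. Ueno and Y. Yamada, \emph{Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. \textbf{19} (1989).
\bibitem[VY]{VY} B. Vicedo and C. Young, \emph{Cyclotomic Gaudin models with irregular singularities}, J. Geom. Phys. \textbf{121} (2017).
\bibitem[Zhu]{Zhu} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. \textbf{9} (1996).
\end{thebibliography}
\end{document}
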